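\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\met}{{\cal MET}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cG}{{\cal G}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\dv}{\mathrm{div}\,}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tM}{\widetilde M}
\newcommand{\Sec}[1]{\vspace{.35in}\noindent{\bf\Large #1}\par\nopagebreak\medskip}
\newcommand{\Sub}[1]{\bigskip\noindent{\bf\large #1}\par\nopagebreak\medskip}
\newcommand{\St}[1]{\medskip\noindent{\bf #1}}
\newcommand{\done}{\hfill$\square$\medskip}

\begin{document}

\title{Teichm\"uller Spaces of Pinched Negatively Curved Metrics in Dimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that there is a universal $\epsilon_0>0$ such that, on every closed 3-manifold and for every $\epsilon\leq\epsilon_0$, the space of $\epsilon$-pinched negatively curved metrics deformation retracts equivariantly onto the metrics of constant curvature. For a closed hyperbolic 3-manifold it follows that this space and its Teichm\"uller space are contractible, and that the theory of bundles with $\epsilon$-pinched fibers coincides with the theory of smooth bundles. This answers, for pinched metrics in dimension three, questions of Burns--Katok and Farrell--Ontaneda. No bound is assumed on the volume, the diameter, the injectivity radius or the derivatives of the curvature, so the metrics may be arbitrarily far from the hyperbolic one. The retraction theorem is false in every dimension greater than three. Its proof does not use geometrization.
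\end{abstract}

\Sec{Section 0. Introduction.}

Throughout, $M$ is a closed connected smooth manifold and $\met(M)$ is its space of Riemannian metrics, with the smooth topology. The group $\R^+\times DIFF(M)$ acts on $\met(M)$ by scaling and pushing forward. Write $DIFF_0(M)$ for the diffeomorphisms homotopic to the identity, and put $\cT(M)=\met(M)/(\R^+\times DIFF_0(M))$.

As in \cite{FO1}, a metric of negative sectional curvature is {\it $\epsilon$-pinched} if
$$\max|sec|\leq(1+\epsilon)\min|sec|.$$
These metrics form a subspace $\met^\epsilon(M)$, whose image in $\cT(M)$ is the {\it Teichm\"uller space} $\cT^\epsilon(M)$. Thus $\met^0(M)$ consists of the metrics of constant negative curvature, and $\met^\infty(M)$ of all negatively curved metrics.

Farrell and Ontaneda \cite{FO3} showed how these spaces classify bundles. For a simply connected pointed space $X$ there is a sequence
$$(*)\hspace{.7in}\big[X,\met^\epsilon(M)\big]\longrightarrow\big[X,\cT^\epsilon(M)\big]\stackrel{F_X}{\longrightarrow}\big[X,\cT(M)\big].\hspace{.7in}$$
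Its middle term classifies bundles with $\epsilon$-pinched fibers, its last term classifies smooth bundles, and $F_X$ forgets the metrics. The underlying problem is whether a family of negatively curved metrics on a hyperbolic manifold can be deformed, through such metrics, to constant curvature. Burns and Katok asked whether $\met^\infty(M)$ is connected (\cite{BK}, Question 7.1). The following is known.

\begin{enumerate}
\item[1.] For surfaces all the spaces $\met^\epsilon(M)$ and $\cT^\epsilon(M)$ are contractible (see \cite{FO1}).

\item[2.] In high dimensions they are not, however small $\epsilon>0$ is. In dimension at least ten, $\met^\epsilon(M)$ is disconnected for every hyperbolic $M$ \cite{FO2}. For suitable high dimensional hyperbolic $M$, depending on $\epsilon$, the space $\cT^\epsilon(M)$ is disconnected and $F_X$ fails to be injective \cite{FO3}, or fails to be constant \cite{FO1}. In every dimension at least four, Gromov and Thurston \cite{GT} found, for each $\epsilon>0$, manifolds with $\met^\epsilon(M)\neq\emptyset$ and $\met^0(M)=\emptyset$.

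\item[3.] In dimension three, Farrell and Ontaneda asked whether the inclusions $\cT^0(M)\subset\cT^\epsilon(M)\subset\cT^\infty(M)\subset\cT(M)$ are homotopically trivial (\cite{FO1}, Introduction, comment 2). Geometrization provides a hyperbolic metric, but no negatively curved path to it. Chow and Hamilton \cite{CH} conjectured that the cross curvature flow provides one; see \cite{BIS}. That flow is known to converge for metrics near a hyperbolic metric \cite{KY} and for metrics that embed locally in Minkowski space \cite{ACFM}.

\item[4.] There are perturbation theorems for pinched metrics. Ye's theorem \cite{Ye} on the Ricci flow requires $\epsilon\leq\epsilon(M)$. The theorems of Tian \cite{Ti} and Hamenst\"adt--J\"ackel \cite{HJ} allow arbitrary volume, but require in addition that an integral of $|\Ric+2g|^2$ over the whole manifold (exponentially weighted in \cite{HJ}) be small, with further conditions in the thin part. They produce a hyperbolic metric close to the given one. Pinching alone cannot do that: for all $\epsilon>0$ and $\lambda>1$ there is an $\epsilon$-pinched closed 3-manifold that is not $\lambda$-bi-Lipschitz to a hyperbolic one \cite{HJ}.
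\end{enumerate}

The order of the quantifiers matters. The examples for $\cT^\epsilon$ in item 2 arise by fixing $\epsilon$ and then letting $M$ grow, so a theorem with $\epsilon\leq\epsilon(M)$ says nothing against them. We show that in dimension three there are no such examples.

\St{Main Theorem.} {\it There is a universal constant $\epsilon_0>0$ with the following property. For every closed 3-manifold $M$ and every $\epsilon\leq\epsilon_0$, there is an $(\R^+\times DIFF(M))$-equivariant strong deformation retraction of $\met^\epsilon(M)$ onto $\met^0(M)$.}

\medskip
Together with Mostow rigidity and Gabai's proof of the Smale conjecture \cite{Ga}, this determines every term of $(*)$.

\St{Corollary 1.} {\it If $M$ is a closed hyperbolic 3-manifold and $\epsilon\leq\epsilon_0$, then $\cT^\epsilon(M)$ and $\met^\epsilon(M)$ are contractible.}

\St{Corollary 2.} {\it For such $M$ and $\epsilon$, every smooth $M$-bundle over a CW complex carries fiberwise $\epsilon$-pinched metrics, and any two choices are homotopic through fiberwise $\epsilon$-pinched metrics. So forgetting the metrics is a bijection of bundle theories, whether or not the base is simply connected.}

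\medskip
The Main Theorem includes the statement that an $\epsilon_0$-pinched closed 3-manifold is hyperbolic. This also follows from Perelman's work, but our proof is independent of it.

We can also deform many metrics that are not pinched at all. Let $\cG_{\Lambda,\theta}(M)$ be the space of metrics with $-\Lambda\leq sec<0$ for which every unit ball of the universal cover is within pointed Gromov--Hausdorff distance $\theta$ of the unit ball of $\mathbb H^3$.

\St{Addendum to the Main Theorem.} {\it For every $\Lambda\geq1$ there is $\theta>0$ such that, for every closed 3-manifold $M$, the inclusion $\cG_{\Lambda,\theta}(M)\subset\met^\infty(M)$ is $DIFF(M)$-equivariantly homotopic to a map into $\met^0(M)$.}

\medskip
The Main Theorem comes from Theorem A below, which says that the pinching can always be improved. For a metric $g$ on a closed 3-manifold put
$$\eta(g)=\max|sec_g+1|,\qquad \cB_\sigma(M)=\{g\in\met(M):\eta(g)\leq\sigma\}.$$

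\St{Theorem A.} {\it There is a universal $\eta_0>0$ with the following property. For every closed 3-manifold $M$ there are a number $s_0>0$ and a continuous $DIFF(M)$-equivariant map $g\mapsto h_g$, from $\cB_{\eta_0}(M)$ to the smooth symmetric 2-tensors, such that $g+sh_g$ is a metric and
$$\eta(g+sh_g)\leq(1-s/2)\,\eta(g)\qquad\mbox{for }0\leq s\leq s_0.$$
If $\eta(g)=0$ then $h_g=0$.}

\medskip
Only the step size $s_0$ depends on $M$. The analytic input is a uniform estimate for the operator on symmetric 2-tensors
$$Lk=\nabla^*\nabla k-2k+2(\tr k)\,g.$$
At a hyperbolic metric $L/2$ is the linearization of $\Ric+2g$, up to a gauge term.

\St{Theorem B.} {\it For each $p\in[2,\infty)$ there are $\eta_p>0$ and $C_p$, depending only on $p$, with the following property. On every closed Riemannian 3-manifold with $\eta(g)\leq\eta_p$, the operator $L:W^{2,p}\to L^p$ is invertible and $\|L^{-1}f\|_p\leq C_p\|f\|_p$.}

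\medskip
Here is the idea of the proof of Theorem A. Let $E$ measure the deviation of the curvature from $-1$. Newton's method asks for a variation $h$ that changes $E$ by $-E$. Theorem B controls $h$ only on average, and where $h$ is large the error terms, of size $|h||E|$, destroy the pinching. We ask instead for a variation that changes $E$ by $-\rho E$, where $\rho\geq1$ is a slowly varying function that is everywhere much larger than $|h|$. Then the gain exceeds the error at every point. The requirement is circular, since $h$ depends on $\rho$, but it defines a contraction of $L^p(M)$. A large exponent $p$ is what allows $\rho$ to vary slowly in spite of the exponential growth of balls.

The construction of $\rho$ is modeled on Rubio de Francia's iteration in the theory of weights \cite{Ru}. Theorem B combines Koiso's inequality \cite{Ko} with the exponential weight method of Davies \cite{Da}. Weighted $L^2$ estimates for $L$ are also the basis of \cite{Ti} and \cite{HJ}. The last stage of our deformation, after $\eta$ has become small in terms of $M$, is Ye's argument \cite{Ye}.

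\St{Remark.} We do not decide whether the full space $\cT^\infty(M)$ is contractible in dimension three, and we have not computed $\epsilon_0$. Nor do we claim that the Ricci flow or the cross curvature flow preserves $\epsilon_0$-pinching.

\Sec{Section 1. Preliminaries.}

From now on $\dim M=3$. The letter $C$ denotes universal constants, $C_p$ denotes constants depending only on $p$, and $K$ denotes constants that may also depend on $M$. None of them depends on the metric, and they may change from line to line. We write $u*v$ for a bilinear contraction of tensors with universal coefficients. Tensors on $M$ are identified with their lifts to the universal cover $\tM$. {\it Distances $d(x,y)$ and balls $B(x,r)$ are always taken in $\tM$}, while $\|\cdot\|_p$ is the $L^p$ norm on $M$.

\Sub{1.1. The tensor $E$ and its variation.}

For a metric $g$ with scalar curvature $R$, put
$$Z=\Ric+2g,\qquad E=Z-\tfrac12(\tr Z)g=\Ric-\tfrac12Rg-g,$$
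and let $A$ be the endomorphism of $TM$ that corresponds to $E$. The Bianchi identity gives $\dv E=0$, where $(\dv E)_j=\nabla^iE_{ij}$. For a unit vector $v$ we have $E(v,v)=-sec(v^\perp)-1$. Hence $\eta(g)$ is the maximum over $M$ of the spectral radius of $A$, and $g$ is negatively curved exactly when all eigenvalues of $1+A$ are positive.

Let $T$ be the $(0,4)$ curvature tensor of $g$ minus the tensor of constant curvature $-1$ formed from $g$. Then $A=J(g)T$, where $J(g)$ is the linear map that takes an algebraic curvature tensor to its Einstein endomorphism. In dimension three $J(g)$ is injective. So $T$, $Z$ and $E$ are universal linear functions of one another.

Let $h$ be a symmetric 2-tensor and $g_s=g+sh$. We use the notation
$$k=h-\tfrac12(\tr h)g,\qquad\omega=\dv k,\qquad S\omega=\mathrm{sym}\nabla\omega-\tfrac12(\dv\omega)g,$$
where $(\mathrm{sym}\nabla\omega)_{ij}=\frac12(\nabla_i\omega_j+\nabla_j\omega_i)$. Note that $h=k-(\tr k)g$. Let $A_s$ be the endomorphism associated with $g_s$, and let $\dot A$ be its derivative at $s=0$. Let $\dot E$ be the derivative at $s=0$ of the {\it contravariant} tensor $E^{ij}(g_s)$. After differentiating we raise and lower indices with $g$.

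\St{Lemma 1.1.1.} {\it There is a bundle endomorphism $Q$ of the symmetric 2-tensors, of the form $Qk=E*k$, such that}
\begin{enumerate}
\item[1.] $\dot E=\frac12(L+Q)k+S\omega$,
\item[2.] $\dv\dot E=E*\nabla k$,
\item[3.] $\dv S\omega=-\frac12(\nabla^*\nabla\omega-\Ric(\omega))$,
\item[4.] $\dot A=\dot E+E*k$.
\end{enumerate}

\noindent{\bf Proof.} The derivative of the Ricci tensor in the direction $h$ is
$$\tfrac12\big(\nabla^*\nabla h+\Ric\circ h+h\circ\Ric-2\mathring Rh\big)+\mathrm{sym}\nabla\omega$$
(\cite{Bes}, 1.174). For the curvature tensor of constant curvature $-1$ we have $\Ric=-2g$ and $\mathring Rh=h-(\tr h)g$. The curvature tensor of $g$ differs from that one by $T$. So the derivative of the covariant tensor $Z$ is
\begin{equation}\label{dZ}
\tfrac12Lh+\mathrm{sym}\nabla\omega+E*h.
\end{equation}
The operator $L$ commutes with $h\mapsto h-\frac12(\tr h)g$. Differentiating the metrics used to pass from $Z_{ij}$ to $E^{ij}$ adds only terms $E*h$. This gives item 1.

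For item 2 differentiate the identity
$$\partial_iE^{ij}+\Gamma^i_{il}E^{lj}+\Gamma^j_{il}E^{il}=0,$$
which holds for every $g_s$, and recall that the derivative of $\Gamma$ is linear in $\nabla h$. Item 3 follows from $\nabla^i\nabla_j\omega_i=\nabla_j\dv\omega+\Ric(\omega)_j$. Item 4 follows from $A^i_j=E^{il}g_{lj}$.\done

No derivative of $E$ appears on the right of item 2. This is why we vary the contravariant tensor, and why no bound on the derivatives of the curvature will be needed.

\St{Lemma 1.1.2.} {\it Suppose $|h|+|\nabla h|\leq\mu$, $s\geq0$ and $s\mu\leq1/2$. Then $g_s$ is a metric and, at every point,}
$$|A_s-A-s\dot A|\leq Cs^2\mu\big(\mu+\mu|A|+|\dot A|\big).$$

\noindent{\bf Proof.} We have $\frac12g\leq g_s\leq\frac32g$. The difference $D$ of the Levi-Civita connections of $g_s$ and $g$ satisfies
$$(g_s)_{lm}D^m_{jk}=\tfrac s2(\nabla_jh_{kl}+\nabla_kh_{jl}-\nabla_lh_{jk}).$$
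This expression is linear in $s$, and $|D|\leq Cs\mu$. The $(0,4)$ curvature tensor of $g_s$ is
$$(g_s)_{lm}\big(R^m_{ijk}+\nabla_iD^m_{jk}-\nabla_jD^m_{ik}+(D*D)^m_{ijk}\big).$$
Move $g_s$ inside the two derivatives, using $\nabla g_s=s\nabla h$. The result is an affine function of $s$ plus a term bounded by $Cs^2\mu^2$. The constant curvature tensor formed from $g_s$ is of the same form. Therefore $T_s=T+s\dot T+O(s^2\mu^2)$.

Write $J_s=J(g_s)$. Since $J$ depends smoothly on the inner product, we have $J_s=J_0+s\dot J+O(s^2\mu^2)$ with $|\dot J|\leq C\mu$. From $\dot A=J_0\dot T+\dot JT$ and the injectivity of $J_0$ we get $|\dot T|\leq C(|\dot A|+\mu|A|)$. The estimate now follows from
$$A_s-A-s\dot A=(J_s-J_0-s\dot J)T+s(J_s-J_0)\dot T+J_s(T_s-T-s\dot T).$$
\done

\Sub{1.2. Local estimates.}

Suppose $-2\leq sec\leq0$. Then $\tM$ has infinite injectivity radius. Its unit balls have volume between two universal positive constants, and they satisfy a uniform Sobolev inequality. Moreover each point is the center of a harmonic chart, of universal radius, in which the metric is uniformly positive definite and bounded in $W^{2,4}\subset C^{1,1/4}$ (see \cite{An}).

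\St{Lemma 1.2.1.} {\it Let $u$ be a smooth 1-form or 2-tensor on $\tM$, and let $F\geq0$ be a constant.}
\begin{enumerate}
\item[1.] {\it If $|\nabla^*\nabla u|\leq10|u|+F$ on $B(x,1)$, then}
$$|u|(x)+|\nabla u|(x)\leq C\big(\|u\|_{L^2(B(x,1))}+F\big).$$
\item[2.] {\it If $u$ depends on time and $|\partial_tu+\nabla^*\nabla u|\leq10|u|$ on $B(x,1)\times[t-1,t]$, then}
$$|u|(x,t)\leq C\sup_{t-1\leq t'\leq t}\|u(t')\|_{L^2(B(x,1))}.$$
\end{enumerate}

\noindent{\bf Proof.} By Kato's inequality $|u|$ is a weak subsolution of the corresponding scalar equation. Moser iteration gives item 2, and in item 1 it gives the stated bound for $|u|$ on $B(x,1/2)$. In a harmonic chart we have
$$g^{ij}\partial_i\partial_ju+\Gamma*\partial u=-\nabla^*\nabla u+(\partial\Gamma+\Gamma*\Gamma)*u.$$
The right side is now bounded in $L^4$, and the coefficients on the left are uniformly H\"older. The interior Calder\'on--Zygmund estimate bounds $u$ in $W^{2,4}$, hence in $C^{1,1/4}$, on a smaller ball.\done

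\Sub{1.3. The averaging operator $W$.}

Suppose $\eta=\eta(g)\leq1/10$. By comparison, spheres in $\tM$ satisfy
\begin{equation}\label{area}
\mathrm{area}\,\partial B(x,r)\leq Ce^{2\sqrt{1+\eta}\,r}\leq Ce^{(2+\eta)r}.
\end{equation}
Fix a smooth function $\chi:[0,\infty)\to[0,1]$ equal to 1 on $[0,1/2]$ and to 0 on $[1,\infty)$. For $f\in L^1(M)$ define
$$Wf(x)=\int_{\tM}w(x,y)f(y)\,dy,\qquad w(x,y)=\int_{\tM}\chi(d(x,z))\,e^{-3d(z,y)}\,dz.$$

\St{Lemma 1.3.1.} {\it For each $j$, $W$ is a bounded operator $L^1(M)\to C^j(M)$ that depends continuously on $g$. If $f\geq0$ then}
\begin{enumerate}
\item[1.] $|\nabla Wf|+|\nabla^2Wf|\leq C\,Wf$,
\item[2.] $\int_{B(x,1)}f\leq C\,Wf(x)$,
\item[3.] $\|Wf\|_1\leq C\|f\|_1$.
\end{enumerate}

\noindent{\bf Proof.} The operator $W$ is the composite of two integral operators on $M$, with kernels $\sum_\gamma e^{-3d(z,\gamma y)}$ and $\sum_\gamma\chi(d(x,\gamma z))$, where $\gamma$ runs over $\pi_1(M)$. By (\ref{area}) the first series converges uniformly, and locally uniformly in $g$. So it is continuous in $(g,z,y)$. The second is a locally finite sum of smooth functions. They depend continuously on $g$ in the smooth topology, because the exponential maps of $\tM$ are diffeomorphisms. This gives the first assertion.

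By Hessian comparison, $x\mapsto\chi(d(x,z))$ is universally bounded in $C^2$. It is supported where $d(x,z)\leq1$. Hence
$$C^{-1}e^{-3d(x,y)}\leq w(x,y),\qquad w+|\nabla_xw|+|\nabla_x^2w|\leq Ce^{-3d(x,y)}.$$
Items 1 and 2 follow. Since $w(\gamma x,\gamma y)=w(x,y)$, unfolding gives
$$\int_MWf=\int_Mf(y)\Big(\int_{\tM}w(x,y)\,dx\Big)dy.$$
By (\ref{area}) the inner integral is at most $C$.\done

The injectivity radius of $M$ does not enter items 1--3. Thus the thin part of $M$ will need no separate treatment.

\Sub{1.4. Bounds that depend on $M$.}

We use the following theorem of Belegradek \cite{Bel}. Its proof rests on the theory of group actions on $\R$-trees.

\St{Theorem.} {\it Given $n\geq3$, a group $\pi$ and numbers $a\leq b<0$, the class of closed Riemannian $n$-manifolds with fundamental group isomorphic to $\pi$ and $a\leq sec\leq b$ is precompact in the Lipschitz topology.}

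\medskip
In negative curvature the injectivity radius is half the length of the shortest essential loop. So for every $g\in\cB_{1/10}(M)$ we have
\begin{equation}\label{cpt}
\vol(M,g)\leq K,\qquad\mathrm{inj}(M,g)\geq K^{-1}.
\end{equation}
The balls of radius $K^{-1}$ about the points of an orbit are then disjoint. Comparing a sum with an integral gives $\sum_\gamma e^{-3d(x,\gamma y)}\leq K$, and therefore
\begin{equation}\label{Wsup}
\|Wf\|_\infty\leq K\|f\|_1.
\end{equation}

\Sec{Section 2. Proof of Theorem A.}

In this section we assume Theorem B, which is proved in Section 3. Let $p\geq2$. Its value is fixed at the end of 2.2, and until then it is important that the constants $C$ do not depend on $p$. We assume
$$\eta=\eta(g)\leq\eta_0(p),$$
where $\eta_0(p)\leq\min\{1/10,\,1/p,\,\eta_p\}$ is a positive number, depending only on $p$, that is small enough for the requirements of 2.1.

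\Sub{2.1. The weight $\rho$.}

We have $|Qk|\leq C\eta|k|$. For $\eta_0(p)$ small it follows that $|Qk|\leq|k|$ and, by Theorem B, that $QL^{-1}$ has norm at most $1/2$ on $L^p$. Then $L+Q=(1+QL^{-1})L$ is invertible, and its inverse has norm at most $C_p$ on $L^p$. For a function $\rho\in L^p(M)$ define
$$k(\rho)=-2(L+Q)^{-1}(\rho E),\qquad\Phi(\rho)=\Big(1+p^p\,W\big(|k(\rho)|^p\big)\Big)^{1/p}.$$
The map $\rho\mapsto k(\rho)$ is linear, and
\begin{equation}\label{kp}
\|k(\rho)\|_p\leq C_p\,\eta\,\|\rho\|_p.
\end{equation}

\St{Lemma 2.1.1.} {\it For $\eta_0(p)$ small, $\Phi$ has a unique fixed point $\rho$ in $L^p(M)$. It satisfies $\rho\geq1$ and $\|\rho\|_p\leq2\,\vol(M)^{1/p}$. Both $\rho$ and $k(\rho)$ are smooth, and they depend continuously on $g$ in the smooth topology.}

\medskip\noindent{\bf Proof.} For fixed $x$, the number $\Phi(\rho)(x)$ is the norm of the pair $(1,p\,k(\rho))$ in the $\ell^p$-sum of $\R$ and $L^p(\tM,w(x,y)dy)$. The triangle inequality gives
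$$|\Phi(\rho)-\Phi(\rho')|^p\leq p^p\,W\big(|k(\rho-\rho')|^p\big).$$
Integrate over $M$ and use Lemma 1.3.1(3) and (\ref{kp}). We obtain
$$\|\Phi(\rho)-\Phi(\rho')\|_p\leq C_p\,\eta\,\|\rho-\rho'\|_p\leq\tfrac12\|\rho-\rho'\|_p$$
if $\eta_0(p)$ is small. Since $\Phi(0)=1$, there is a unique fixed point, and it obeys the stated bounds. The equation $\rho=\Phi(\rho)$ and Lemma 1.3.1 show that $\rho$ is smooth. Then $k(\rho)$ is smooth by elliptic regularity.

The operators $(L+Q)^{-1}$ and $W$ depend continuously on $g$, and the contraction constant is uniform. So the fixed point depends continuously on $g$ in $L^p$. Lemma 1.3.1 improves this to continuity of $\rho$ in every $C^j$, and elliptic estimates do the same for $k(\rho)$.\done

From now on $\rho$ is this fixed point. We put $k=k(\rho)$ and
$$h_g=h=k-(\tr k)g.$$
The construction uses nothing but the metric, so it is $DIFF(M)$-equivariant. If $E=0$ then $h=0$.

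\St{Lemma 2.1.2.} {\it At every point,
$$|\nabla\rho|+|\nabla^2\rho|\leq\frac Cp\,\rho,\qquad|k|+|\nabla k|\leq\frac Cp\,\rho.$$
Moreover $\rho\leq C\rho(x)$ on $B(x,1)$.}

\medskip\noindent{\bf Proof.} By Lemma 1.3.1(1), the function $u=\rho^p=1+p^pW(|k|^p)$ satisfies $|\nabla u|+|\nabla^2u|\leq Cu$. The first estimate follows from
$$\nabla\rho=\frac\rho p\,\frac{\nabla u}u,\qquad\nabla^2\rho=\frac\rho p\Big(\frac{\nabla^2u}u-\big(1-\tfrac1p\big)\frac{\nabla u\otimes\nabla u}{u^2}\Big).$$
Integrating $\nabla\log\rho$ along geodesics gives the last assertion.

By Lemma 1.3.1(2) we have $\int_{B(x,1)}|k|^p\leq Cp^{-p}\rho(x)^p$. Take $p$-th roots and use H\"older's inequality on the unit ball. This gives $\|k\|_{L^2(B(x,1))}\leq C\rho(x)/p$, with $C$ independent of $p$. The zero order part of $L$ has eigenvalues $-2$ and $4$. So the equation $(L+Q)k=-2\rho E$ implies
\begin{equation}\label{keq}
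|\nabla^*\nabla k|\leq5|k|+C\eta\,\rho(x)\qquad\mbox{on }B(x,1).
\end{equation}
Since $\eta\leq1/p$, Lemma 1.2.1(1) gives the second estimate.\done

\Sub{2.2. The first variation of the curvature.}

\St{Proposition 2.2.1.} {\it If $p$ is larger than a universal constant, then at every point}
$$|\dot A+\rho A|\leq\frac Cp\,\eta\,\rho.$$

\noindent{\bf Proof.} By Lemma 1.1.1(1) and the definition of $k$,
\begin{equation}\label{Edot}
\dot E=-\rho E+S\omega.
\end{equation}
We must show that the gauge term $S\omega$ is small. Take the divergence of (\ref{Edot}), and use $\dv E=0$ and items 2 and 3 of Lemma 1.1.1. We get
$$\nabla^*\nabla\omega-\Ric(\omega)=-2E(\nabla\rho,\cdot)+E*\nabla k.$$
Call the right side $\xi$. By Lemma 2.1.2 we have $|\xi|\leq C\eta\rho/p$.

Let $\lambda=\max_M|\omega|/\rho$, and suppose $\lambda>0$. At a point where this maximum is attained, $|\omega|-\lambda\rho$ is smooth and takes its maximum value zero. Write $\Delta=-\nabla^*\nabla$. Since $\Ric\leq-g$, at that point Kato's inequality and Lemma 2.1.2 give
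$$\lambda\rho-|\xi|\ \leq\ \frac{\langle\Delta\omega,\omega\rangle}{|\omega|}\ \leq\ \Delta|\omega|\ \leq\ \lambda\Delta\rho\ \leq\ \frac Cp\,\lambda\rho.$$
For $p$ large the last term is at most $\lambda\rho/2$. Hence $\lambda\leq C\eta/p$, that is, $|\omega|\leq C\eta\rho/p$ everywhere.

Now apply Lemma 1.2.1(1) to $\omega$, using $\rho\leq C\rho(x)$ on $B(x,1)$. It gives $|\nabla\omega|\leq C\eta\rho/p$. By (\ref{Edot}) and Lemma 1.1.1(4) we have
$$\dot A+\rho A=S\omega+E*k,$$
and both terms on the right are bounded by $C\eta\rho/p$.\done

We now fix a universal value of $p$, so large that Proposition 2.2.1 gives
\begin{equation}\label{quarter}
|\dot A+\rho A|\leq\tfrac14\,\eta\,\rho,
\end{equation}
and we set $\eta_0=\eta_0(p)$. No constant so far depends on $M$.

\Sub{2.3. Completion of the Proof of Theorem A.}

It remains to choose the step size. By Lemma 2.1.1, (\ref{cpt}) and (\ref{kp}) we have $\|k\|_p\leq K\eta$. Then (\ref{Wsup}) gives $W(|k|^p)\leq K\eta^p$. It follows that $\rho\leq K$ and, by Lemma 1.3.1(2), that $\|k\|_{L^2(B(x,1))}\leq K\eta$ for all $x$. From (\ref{keq}), Lemma 1.2.1(1) and (\ref{quarter}) we obtain
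$$|h|+|\nabla h|\leq K\eta,\qquad|\dot A|\leq K\eta.$$
By Lemma 1.1.2 there is $s_0\in(0,1]$, depending only on $M$, such that for $0\leq s\leq s_0$ the tensor $g_s$ is a metric, $s\rho\leq1$, and
$$|A_s-A-s\dot A|\leq Ks^2\eta^2\leq\tfrac14s\eta.$$
The $g$-operator norm of $A$ is at most $\eta$. By (\ref{quarter}) and $\rho\geq1$, the $g$-operator norm of $A_s$ is therefore at most
$$(1-s\rho)\eta+\tfrac14s\rho\eta+\tfrac14s\eta\ \leq\ (1-s/2)\,\eta.$$
The spectral radius of $A_s$ is bounded by this operator norm. Hence $\eta(g_s)\leq(1-s/2)\eta$, and Theorem A follows.\done

\Sec{Section 3. Proof of Theorem B.}

We interpolate between exponential decay of the semigroup $e^{-tL}$ on $L^2$ and very slow growth on $L^\infty$. Let $\eta=\eta(g)\leq1/10$, and let
$$q(k)=\int|\nabla k|^2-2|k|^2+2(\tr k)^2$$
be the quadratic form of $L$. The first lemma is Koiso's inequality \cite{Ko}.

\St{Lemma 3.1.} {\it For every symmetric 2-tensor $k$ of class $W^{1,2}$ on $M$ or on $\tM$ we have $q(k)\geq(1-C\eta)\int|k|^2$.}

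\medskip\noindent{\bf Proof.} We may take $k$ smooth with compact support. The splitting into multiples of $g$ and traceless tensors is parallel and orthogonal, so we can treat the two parts separately. For multiples of $g$ we have $q(k)\geq4\int|k|^2$. For traceless $k$, integration by parts and commutation of derivatives give
$$0\leq\int\tfrac12|\nabla_ik_{jl}-\nabla_jk_{il}|^2+|\dv k|^2=\int|\nabla k|^2+\langle\Ric\circ k-\mathring Rk,\,k\rangle.$$
Here $\Ric\circ k-\mathring Rk=-3k+E*k$. So $\int|\nabla k|^2\geq(3-C\eta)\int|k|^2$.\done

In particular, for small $\eta$ the operator $L$ is positive, and
\begin{equation}\label{L2}
\|e^{-tL}f\|_2\leq e^{-(1-C\eta)t}\|f\|_2.
\end{equation}

\St{Lemma 3.2.} {\it Let $0<a\leq1$ and $\eta\leq a$. Then, for all $t\geq0$,}
$$\|e^{-tL}f\|_\infty\leq Ca^{-1/2}\,e^{(3a+C\eta)t}\,\|f\|_\infty.$$

\noindent{\bf Proof.} By approximation we may take $f$ smooth. Let $u(t)$ be the lift of $e^{-tL}f$ to $\tM$. Fix $x\in\tM$ and put $\phi(y)=e^{-(1+a)d(x,y)}$. By (\ref{area}) we have $\int_{\tM}\phi^2\leq C/a$. The tensor $u$ and its derivatives are bounded on bounded time intervals. So $\phi u\in W^{1,2}(\tM)$, and we may integrate by parts. Using $|\nabla\phi|=(1+a)\phi$ and Lemma 3.1 we get
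$$\frac12\frac d{dt}\int_{\tM}\phi^2|u|^2=-q(\phi u)+\int_{\tM}|\nabla\phi|^2|u|^2\leq\big((1+a)^2-1+C\eta\big)\int_{\tM}\phi^2|u|^2.$$
Since $(1+a)^2-1\leq3a$, it follows that
$$\|\phi u(t)\|_{L^2(\tM)}\leq Ca^{-1/2}e^{(3a+C\eta)t}\|f\|_\infty.$$
On $B(x,1)$ we have $\phi\geq e^{-2}$. So for $t\geq1$, Lemma 1.2.1(2) gives the required bound on $|u|(x,t)$. For $t\leq1$ the maximum principle gives $\|u(t)\|_\infty\leq e^{2t}\|f\|_\infty$.\done

\noindent{\bf Remark.} This lemma rests on a numerical coincidence. To make bounded tensors square integrable on $\mathbb H^n$, the weight must cost $(n-1)^2/4$. Koiso's inequality supplies $n-2$. The two numbers agree only for $n=3$.

\medskip
Take $a=1/(3p)$. Complexify, and trivialize the bundle of symmetric tensors by a measurable orthonormal frame. The Riesz--Thorin theorem, applied to (\ref{L2}) and Lemma 3.2, gives
$$\|e^{-tL}f\|_p\leq C_p\exp\Big[\Big(-\frac2p+\frac1p+C\eta\Big)t\Big]\|f\|_p\leq C_p\,e^{-t/(2p)}\|f\|_p,$$
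provided $\eta\leq\eta_p$ for a suitable $\eta_p>0$. Since $L$ is elliptic, self-adjoint and positive, $L:W^{2,p}\to L^p$ is invertible and $L^{-1}=\int_0^\infty e^{-tL}dt$. Integrating the last estimate gives Theorem B.\done

\Sec{Section 4. Proof of the Main Theorem and the Corollaries.}

Theorem A lets us make $\eta$ as small as we please in terms of $M$. After that the following version of Ye's theorem \cite{Ye} applies. We prove it in Section 5.

\St{Proposition 4.1.} {\it Given $M$ and $\sigma>0$ there is $\tau>0$ with the following property. For each $g\in\cB_\tau(M)$, the solution $g_t$ of $\partial_tg_t=-2(\Ric+2g_t)$ that starts at $g$ exists for all $t\geq0$, stays in $\cB_\sigma(M)$, and converges smoothly to a metric $g_\infty$ of curvature $-1$. The map $(g,t)\mapsto g_t$ is continuous on $\cB_\tau(M)\times[0,\infty]$.}

\medskip\noindent{\bf Proof of the Main Theorem.} Put $\epsilon_0=2\eta_0$. Let $0<\epsilon\leq\epsilon_0$ and $\sigma=\epsilon/(2+\epsilon)$. Then $\sigma\leq\eta_0$ and $(1+\sigma)/(1-\sigma)=1+\epsilon$. In particular $\cB_\sigma(M)\subset\met^\epsilon(M)$.

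By Theorem A, the map $\Psi(g)=g+s_0h_g$ sends $\cB_\sigma(M)$ to itself, and the straight line homotopy from the identity to $\Psi$ stays in $\cB_\sigma(M)$. Take $\tau$ from Proposition 4.1 and choose $m$ with $(1-s_0/2)^m\sigma\leq\tau$. Then $\Psi^m$ maps $\cB_\sigma(M)$ into $\cB_\tau(M)$. Concatenate the straight line homotopies from $\Psi^{j}$ to $\Psi^{j+1}$, for $0\leq j<m$, and follow them by the flow of Proposition 4.1. Each stage is $DIFF(M)$-equivariant and fixes the metrics of curvature $-1$. So we obtain an equivariant strong deformation retraction $H_t$ of $\cB_\sigma(M)$ onto $\cB_0(M)$.

For $g\in\met^\epsilon(M)$ let $c(g)=\frac12(\max|sec_g|+\min|sec_g|)$. The function $c$ is continuous and $DIFF(M)$-invariant. It satisfies $c(\lambda g)=c(g)/\lambda$ and $c(g)g\in\cB_\sigma(M)$. Therefore
$$(g,t)\longmapsto c(g)^{-1}H_t\big(c(g)g\big)$$
is an $(\R^+\times DIFF(M))$-equivariant strong deformation retraction of $\met^\epsilon(M)$ onto $\met^0(M)$.\done

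\noindent{\bf Proof of Corollary 1.} By equivariance the deformation descends to a deformation retraction of $\cT^\epsilon(M)$ onto $\cT^0(M)$, which is a point by Mostow rigidity. Also $\met^\epsilon(M)$ is homotopy equivalent to $\met^0(M)\cong\R^+\times DIFF_0(M)$. Gabai \cite{Ga} proved that $DIFF_0(M)$ is contractible for every closed hyperbolic 3-manifold.\done

\noindent{\bf Proof of Corollary 2.} Fiberwise $\epsilon$-pinched metrics are the sections of the associated bundle with fiber $\met^\epsilon(M)$. This fiber is contractible. So over a CW complex a section exists, and it is unique up to homotopy.\done

\Sec{Section 5. Proof of Proposition 4.1.}

We may assume that $\sigma$ is smaller than any given universal constant. The velocity of the flow is $h=-2Z$. In the notation of 1.1 we then have $k=-2E$ and $\omega=0$. So (\ref{dZ}) becomes
\begin{equation}\label{flow}
\partial_tZ=-LZ+Z*Z.
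\end{equation}
Let $[0,t_*)$ be the maximal interval on which the solution exists and satisfies $\eta(g_t)<\sigma$. The solution can be continued as long as its curvature is bounded \cite{Ha}.

On this interval $(\partial_t-\Delta)|Z|^2\leq C|Z|^2$. The maximum principle gives $\eta(g_t)\leq C\tau$ for $t\leq2$. For small $\tau$ this is at most $\sigma/2$, and $t_*>2$.

Next, (\ref{flow}) and Lemma 3.1 give
$$\frac d{dt}\|Z\|_2^2\leq(-2+C\sigma)\|Z\|_2^2\leq-\|Z\|_2^2.$$
The term $C\sigma$ here includes the variation of the norm and of the volume form. With (\ref{cpt}) we get $\|Z\|_2\leq K\tau e^{-t/2}$.

For $1\leq t<t_*$, Shi's estimates \cite{Sh} bound $|\nabla^jZ|$ by a constant depending only on $j$. Integrating by parts $j$ times bounds $\|\nabla^jZ\|_2^2$ by a constant multiple of $\|Z\|_2\|\nabla^{2j}Z\|_2$. By (\ref{cpt}) and the curvature bound, the embedding $W^{2,2}\subset C^0$ has norm at most $K$. Hence, for each $j\geq0$,
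\begin{equation}\label{decay}
\|\nabla^jZ\|_\infty\leq K_j\,\tau^{1/2}e^{-t/4}\qquad(1\leq t<t_*),
\end{equation}
where $K_j$ depends only on $M$ and $j$. For small $\tau$ the case $j=0$ gives $\eta(g_t)\leq\sigma/2$. So $t_*=\infty$.

The bounds (\ref{decay}) are integrable in time. It follows, as in \cite{Ha}, that $g_t$ converges in every $C^j$ to a metric with $Z=0$, that is, of curvature $-1$. On finite time intervals the solution depends continuously on the initial metric, by DeTurck's reduction to a parabolic system. By (\ref{decay}), the convergence in each $C^j$ is locally uniform in the initial metric. This gives continuity at $t=\infty$.\done

\Sec{Section 6. Proof of the Addendum.}

By the Main Theorem it is enough to deform $\cG_{\Lambda,\theta}(M)$ equivariantly into $\met^{\epsilon_0}(M)$, through negatively curved metrics. We do this in one linear step. In this section the constants $C$ may depend on $\Lambda$. With that convention the statements of 1.2 hold whenever $-\Lambda\leq sec\leq0$.

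Choose $N=N(\Lambda)\geq3$ such that $|Qk|\leq(N-3)|k|$ for all metrics with these curvature bounds. At a maximum point of $|k|$ we have
$$\langle(L+Q+N)k,k\rangle\geq|k|^2.$$
So the elliptic operator $L+Q+N$, which has index zero, is invertible. Define $k$ by
\begin{equation}\label{N}
(L+Q+N)k=-2E,
\end{equation}
and put $h=k-(\tr k)g$. The tensor $h$ depends continuously and equivariantly on $g$, and $\|k\|_\infty\leq2\|E\|_\infty\leq C$. By the proof of Lemma 1.2.1, $k$ is uniformly bounded in $W^{2,4}$ in harmonic charts. Let $\mu=\sup(|h|+|\nabla h|)$.

\St{Claim.} {\it As $\theta\to0$ we have $\mu\to0$, uniformly in $M$ and in $g\in\cG_{\Lambda,\theta}(M)$.}

\medskip\noindent{\bf Proof of the Claim.} Let $g_i\in\cG_{\Lambda,\theta_i}(M_i)$ with $\theta_i\to0$. Work in a harmonic chart of $\tM_i$ centered at a maximum point of $|k_i|$. Along a subsequence, $g_i$ and $k_i$ converge in $C^1$, and weakly in $W^{2,4}$, to limits $\bar g$ and $\bar k$.

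Near the center, $\bar g$ is isometric as a metric space to an open subset of $\mathbb H^3$. An isometry between $C^{1,\alpha}$ metrics is $C^2$ \cite{CaH}, and the coordinates are harmonic for $\bar g$. So $\bar g$ is a smooth hyperbolic metric in these coordinates. Curvature is linear in the second derivatives of the metric. Hence $E_i$ converges weakly to zero, and so does $Q_ik_i$. Passing to the limit in (\ref{N}) gives $(L+N)\bar k=0$.

Thus $\bar k$ is smooth, and $|\bar k|$ has a maximum at the center. Since $N>2$, this forces $\bar k=0$. Therefore $\|k_i\|_\infty\to0$. Interpolation with the uniform $C^{1,1/4}$ bound gives $\|\nabla k_i\|_\infty\to0$.\done

By Lemma 1.1.1(1) and (\ref{N}),
$$\dot E=-E-\tfrac N2k+S\omega.$$
Take the divergence and use Lemma 1.1.1(2),(3). Since $|\omega|\leq C|\nabla k|\leq C\mu$, we get $|\nabla^*\nabla\omega|\leq C\mu$. Lemma 1.2.1(1) then gives $|\nabla\omega|\leq C\mu$. Hence $|\dot A+A|\leq C\mu$. For $\mu\leq1/2$, Lemma 1.1.2 yields
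$$|A_s-(1-s)A|\leq Cs\mu\qquad(0\leq s\leq1).$$
By the Claim we can choose $\theta$ so that the number $C\mu$ in this estimate is at most $\epsilon_0/(2+\epsilon_0)$, which is less than $1/2$. Then $g+h\in\met^{\epsilon_0}(M)$.

Finally, $1+A$ is positive definite because $g$ is negatively curved. So for every $g$-unit vector $v$,
$$g\big((1+A_s)v,v\big)\geq(1-s)\,g\big((1+A)v,v\big)+s/2>0.$$
The eigenvalues of $1+A_s$ are real, and by this inequality they are positive. Hence $g+sh$ is negatively curved for all $s\in[0,1]$, and the Addendum follows.\done

\end{document}
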